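# Beliaev damping and the zero-temperature quantum Boltzmann equation from many-body Schrödinger dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional Bose gas of density $\rho\gg1$ with pair potential $v/\rho$, in a periodic box whose side is an arbitrarily large power of $\rho$. We create finitely many phonons above the exact ground state and follow the Schrödinger evolution up to any multiple of the kinetic time $t=\rho$. We prove that each phonon decays exponentially at Beliaev's rate, and that the phonon distribution converges to the solution of the three-phonon quantum Boltzmann equation at zero temperature. No $c$-number substitution, closure assumption or noise is used.

## 1. Introduction

### 1.1 Previous results

Bogoliubov theory describes a condensed Bose gas as a free gas of phonons. At density $\rho$ and coupling $1/\rho$, three-phonon processes are expected to make the dynamics irreversible at times $t\sim\rho$. The best previous results known to us are the following.

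- Chen and Hott [4] extracted the three-phonon collision operator from the many-body dynamics, for a positive density of excitations. Their sequel [5] reaches $t\sim(\log\rho)^2$. On these times collisions change the distribution by $\rho^{-1+o(1)}$.
- Benedikter, Boccato and Morellini [2] proved that finitely many excitations on the unit torus follow the collisionless Bogoliubov dynamics for $t\ll\rho^{1/2}$.
- In large volume, the Bogoliubov spectrum [9] and the Bogoliubov dynamics at fixed times [19] are known when the volume is less than a small power of $\rho$. The Hartree dynamics is known in the thermodynamic limit at fixed times [12].
- The phonon lifetime was predicted by Beliaev [1] in 1958. Dereziński, Li and Napiórkowski [8] and Dereziński and Pettinari [10] computed it in lowest-order perturbation theory, without controlling the many-body evolution.

Results at the kinetic time exist for other systems, including classical waves [7, 17] and a Fermi gas [18]. Here we reach the kinetic time for the interacting Bose gas.

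### 1.2 The result

Let $\mathbb T=(\mathbb R/L\mathbb Z)^3$ and $N=\rho L^3\in\mathbb N$. On $L^2_{\rm sym}(\mathbb T^N)$ let
$$H=-\frac12\sum_{j=1}^N\Delta_j+\frac1\rho\sum_{i<j}v(x_i-x_j),$$
with $v$ periodized. Let $\Psi_0>0$ be the normalized ground state and $E_0$ its energy. Put
$$\Omega_k=\omega(|k|)=\sqrt{k^4/4+k^2\hat v(k)},\qquad S_k=\frac{k^2}{2\Omega_k}.$$

**Assumption.** The function $\hat v\in C_c^\infty(\mathbb R^3)$ is radial and nonnegative, $\hat v(0)>0$, and $\omega''(r)\ge c\min(r,1)$ for some $c>0$.

The convexity condition makes every phonon unstable. It holds for all small positive multiples of any $v$ satisfying the other conditions. Indeed, with $y=r^2$ and $G(y)=\hat v(r)+y/4$, one has $\omega''=rG^{-1/2}(3G'+2yG''-yG'^2/G)$.

For $k=p+q$ define the decay amplitude and the energy-shell measure by
$$\mathcal M(p,q)=\frac{k\cdot p\,S_q+k\cdot q\,S_p+p\cdot q\,S_k-\frac12(p^2+q^2+k^2)S_pS_qS_k}{4\sqrt{S_pS_qS_k}},$$
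$$\mathsf s_k(dq)=\delta(\Omega_{k-q}+\Omega_q-\Omega_k)\frac{dq}{(2\pi)^3}.$$
The decay rate is $\gamma(k)=\pi\int\mathcal M(k-q,q)^2\,\mathsf s_k(dq)$. The zero-temperature Boltzmann equation, in weak form, is
$$\frac d{d\tau}\int h\,df_\tau=\pi\iint\mathcal M(k-q,q)^2\,[h(k-q)+h(q)-h(k)]\;\mathsf s_k(dq)\,f_\tau(dk).\tag{1.1}$$
This is the three-phonon equation with the factor $(1+f_p)(1+f_q)f_k-f_pf_q(1+f_k)$ linearized at $f=0$. Its generator is bounded on functions on any ball centred at $0$, so it has a unique solution supported in such a ball.

Phonons are counted by the operators
$$b_k=\frac{-i}{\sqrt{2N\Omega_k}}\sum_je^{-ik\cdot x_j}\,\frac k{|k|}\cdot(\nabla_j-\nabla_j\log\Psi_0),\qquad 0\ne k\in\tfrac{2\pi}L\mathbb Z^3.$$
They are number-conserving versions of Bogoliubov's annihilation operators, and $b_k\Psi_0=0$ exactly.

**Theorem 1.** *Fix $K\ge3$ and $T<\infty$, and let $\rho\to\infty$ with $\rho^3\le L\le\rho^K$. Fix $P_1,\dots,P_{n_0}\in\mathbb R^3$ such that no nonempty subfamily sums to zero, and let $P_a^L\in\frac{2\pi}L\mathbb Z^3$ converge to $P_a$. Let $\Psi(0)$ be the normalization of*
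$$\prod_{a=1}^{n_0}\Big(\sum_{j=1}^Ne^{iP^L_a\cdot x_j}\Big)\Psi_0,$$
*and let $\Psi(t)=e^{-it(H-E_0)}\Psi(0)$. The following hold uniformly for $\tau\in[0,T]$.*

*(a) (Beliaev damping.) There is a continuous real radial function $\Delta$, depending only on $v$, such that*
$$\langle\Psi(0),\Psi(\tau\rho)\rangle=\prod_a\exp\Big(-i\tau\rho\,\Omega_{P_a^L}-i\tau\Delta(P_a)-\frac\tau2\gamma(P_a)\Big)+o(1).$$

*(b) (Boltzmann equation.) For every $h\in C_c(\mathbb R^3\setminus\{0\})$,*
$$\sum_kh(k)\,\|b_k\Psi(\tau\rho)\|^2\longrightarrow\int h\,df_\tau,$$
*where $f_\tau$ solves (1.1) with $f_0=\sum_a\delta_{P_a}$.*

Both statements follow from a norm approximation of the whole wave function (Proposition 11).

For $n_0=1$, part (a) and Lévy's continuity theorem show that the spectral measure of $\rho(H-E_0-\Omega_{P^L})$ in $\Psi(0)$ tends to a Cauchy law of full width $\gamma(P)$. Thus the phonon peak of the dynamic structure factor is Lorentzian.

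With $r_1=|k-q|$, $r_2=|q|$ and the azimuth $\varphi$ around $k$,
$$\mathsf s_k(dq)=\frac{r_1r_2\,dr_2\,d\varphi}{(2\pi)^3|k|\,\omega'(r_1)},\qquad 0<r_2<|k|,\quad\omega(r_1)+\omega(r_2)=\Omega_k.\tag{1.2}$$
As $k\to0$ the three momenta become collinear and $\mathcal M^2\sim\frac98\omega'(0)|k|r_1r_2$. This gives Beliaev's law $\gamma(k)\sim3|k|^5/(320\pi)$.

The theorem concerns finitely many initial phonons and boxes of polynomial size. We do not derive the nonlinear equation for a positive density of excitations, and we do not take $L\to\infty$ at fixed $\rho$.

### 1.3 Strategy

We work in the density variables of Bogoliubov and Zubarev [3]. There are two main new steps.

First, we determine the true ground state to all orders in $\rho^{-1/2}$ (Section 3). The zero-point energy of the box far exceeds the cost of a large local density fluctuation, so we exclude such fluctuations by a local truncation.

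Second, we bound the recombination of phonons under the true evolution (Section 6). The bound for $n$ phonons depends only on the square root of the bound for $n+1$ phonons. Hence $\log\log\rho$ iterations remove all dependence on $\rho$, and it then suffices to analyse a fixed number of decays (Section 7).

## 2. Conventions

Put
$$\lambda=\rho^{-1/2},\qquad\ell=\lceil\log_2\log\rho\rceil,\qquad R_0=\rho^{1/10},\qquad R_1=\rho^{1/5}.$$
Constants $c,C$ do not depend on $\rho$ or $L$, and $\rho$ is always large. An integer is *moderate* if it is at most $\ell^a$, and a quantity is *tame* if it is at most $\exp(\ell^a)$, for some fixed $a$.

We write $\Theta$ for a tame quantity that may change from line to line. Thus $\Theta=\rho^{o(1)}$. The number $\log L$, factorials of moderate integers, and moderate powers of tame quantities are tame.

We write $e_k=e^{ik\cdot x}$ and $\int_k=L^{-3}\sum_{k\ne0}$. Functions of $k$ also denote Fourier multipliers. The kernel $\chi_\Lambda$ is a smooth frequency cutoff, equal to $1$ for $|k|\le\Lambda$ and to $0$ for $|k|\ge2\Lambda$. Define
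$$u_k=\frac{\Omega_k-k^2/2}{k^2}=\frac{1-S_k}{2S_k}.$$
Then $u$ vanishes for $|k|\ge k_0$, the radius of $\operatorname{supp}\hat v$, and $0\le1-S\le C\hat v$.

Let $\|\cdot\|_{\mathcal W}$ be the total variation of the convolution kernel of a multiplier. By scaling, the smooth piece of $e^{-t\Omega}$ on a dyadic shell $|k|\sim\delta$ has $\mathcal W$-norm at most $Ce^{-ct\omega(\delta)}$. Only $\delta\gtrsim1/L$ occur, and $e^{-t\Omega}$ is the heat multiplier for $|k|\ge k_0$. Summing over shells gives
$$\|k^2u\|_{\mathcal W}\le C,\qquad\|ku\|_{\mathcal W}+\sup_{t\ge0}\|e^{-t\Omega}\|_{\mathcal W}+\int_0^\infty\|ke^{-t\Omega}\|_{\mathcal W}\,dt\le C\log L.\tag{2.1}$$
Consequently, for moderate $n$, the bounded multiplier
$$\frac{k_i}{\Omega_{k_1}+\dots+\Omega_{k_n}}=\int_0^\infty k_i\prod_je^{-t\Omega_{k_j}}\,dt\tag{2.2}$$
has tame $\mathcal W$-norm.

## 3. The ground state

### 3.1 Local energy and formal solution

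Let $\xi=\lambda(\sum_j\delta_{x_j}-\rho)$ and $\xi(f)=\int f\xi$. Then $\xi$ has mean zero and $1+\lambda\xi\ge0$. After subtracting a constant from $H$, the potential energy is $\frac12\langle\xi,v*\xi\rangle$. A functional $F(\xi)$ with functional derivative $F'(x)$ satisfies $\nabla_jF=\lambda\nabla F'(x_j)$.

For a real vector field $A(x)=A(x;\xi)$, put
$$\mathsf DA(x)=\nabla_{x'}\cdot\frac{\delta A(x)}{\delta\xi(x')}\Big|_{x'=x},$$
$$\mathcal H(\xi,A)=\frac12\langle\xi,v*\xi\rangle+\frac12\int\xi\operatorname{div}A+\frac12\int(1+\lambda\xi)(\mathsf DA-|A|^2).$$
If $A$ is Lipschitz, integration by parts gives
$$\langle\Psi,H\Psi\rangle=\frac12\sum_j\|(\nabla_j+\lambda A(x_j))\Psi\|^2+\langle\Psi,\mathcal H(\xi,A)\Psi\rangle.\tag{3.1}$$

We solve $\mathcal H=\text{const}$ by a formal series $A=\sum\lambda^jA_j$, with $A_j=\nabla U_j'$. At order zero take $U_0=\frac12\langle\xi,u\xi\rangle$, which works because $\hat v=k^2(u+u^2)$. At order $j\ge1$ we require, up to an additive constant,
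$$\int(\Omega\xi)U_j'=\frac12\int\Big(\mathsf DA_j+\xi\,\mathsf DA_{j-1}-\sum_{\substack{a+b=j\\a,b\ge1}}A_a\cdot A_b-\xi\sum_{a+b=j-1}A_a\cdot A_b\Big).\tag{3.2}$$
The left side multiplies the Fourier kernel of degree $n$ by $\sum_i\Omega_{k_i}$, whereas $U_j\mapsto\int\mathsf DA_j$ lowers the degree by two. So (3.2) is solved from the top degree downwards. The resulting $U_j$ is a translation-invariant polynomial of degree at most $j+2$ and of the parity of $j$. We always project kernels to have mean zero in each variable paired with $\xi$.

In particular, $U_1$ is cubic with symmetric Fourier kernel $u_3/6$, where
$$u_3(k_1,k_2,k_3)=\frac{\sum_{i<j}k_i\cdot k_j\,u_{k_i}u_{k_j}}{\Omega_{k_1}+\Omega_{k_2}+\Omega_{k_3}}.\tag{3.3}$$

Write $A_j(x)=\sum_n\int w_{j,n}(x,x_1,\dots,x_n)\prod_i\xi(dx_i)$. For moderate $j$, the kernels have tame frequencies, and $\int|w_{j,n}|\,dx_1\cdots dx_n$ is tame. Indeed, $A_j$ is a sum of $e^{O(j^2)}$ terms, each built from $A_0$ by $O(j^2)$ operations. The operations are products, $\mathsf D$, integration over $x$, removal of means, and the multipliers (2.2). By (2.1) and Bernstein's inequality, each costs a tame factor, and each at most doubles the frequencies. For fixed $j$, the same construction gives Fourier kernels that are bounded and compactly supported, uniformly in $L$.

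Fix a moderate $M\ge\ell$, and let $A=\sum_{j\le M}\lambda^jA_j$ and $U=\sum_{j\le M}\lambda^jU_j$. The nonconstant terms of $\mathcal H(\cdot,A)$ have order $\lambda^j$ with $j>M$, and degree at most $j+2$. Hence there is a number $E_*$ such that
$$|\mathcal H(y,A)-E_*|\le\rho^{-cM}\quad\text{whenever }\int y=0\text{ and }\|y\|_\infty\le2R_1.\tag{3.4}$$

Let $\mu=\Psi_0^2\,dx$, with expectation $\mathbb E$. Norms of functions of the configuration are taken in $L^2(\mu)$. Let $\theta_1$ be the convolution of $\langle x\rangle^{-4}$ with a nonzero, nonnegative, even Schwartz function whose Fourier transform is supported in the unit ball. Kernels on $\mathbb R^3$ are periodized when used on $\mathbb T$. The maximal local density is
$$\mathfrak n=\sup_x\,\rho^{-1}\sum_j\theta_1(x-x_j).$$

**Proposition 2.** *For moderate $M\ge\ell$ and tame $\Lambda\ge1$:*

*(a) $\mathbb E\sum_j|\nabla_j\log\Psi_0+\lambda A(x_j)|^2\le\rho^{-cM}$.*

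*(b) $\mu(\|\chi_\Lambda*\xi\|_\infty>CR_0)\le\rho^{-cM}$.*

*(c) $\mathbb E[\mathfrak n|F|^2]\le C\|F\|^2+C\lambda\|\nabla F\|^2$ for all $F$.*

The proof occupies the rest of this section.

### 3.2 A smoothed density

Enlarge $\Lambda$ so that it exceeds all frequencies of the original cutoff, of $v$, and of the kernels of $A$, $|A|^2$ and $\mathsf DA$. Let $\hat\zeta(k)=\hat\zeta_1(k/\Lambda)$, where $\hat\zeta_1$ is smooth, positive and radial, equals $1$ for $|k|\le1$, and equals $|k|^{-10}$ for $|k|\ge2$. Put
$$y=\zeta*\xi,\qquad\theta=\Lambda^3\theta_1(\Lambda\,\cdot),\qquad Y=\int|y|1_{|y|>R_1}.$$
Then $A(\xi)=A(y)$ and $\mathcal H(\xi,A)=\mathcal H(y,A)$. The kernels $\zeta$, $\Lambda^{-1}\nabla\zeta$ and that of $\hat\zeta^{1/2}$ are bounded in modulus by $C\theta$.

Since $\hat\zeta=1$ on $\operatorname{supp}\hat\theta$, for $h\ge0$ we have
$$\int(1+\lambda\xi)\,\theta*h=\int(1+\lambda y)\,\theta*h\le C\|h\|_1+C\lambda\|h\|_\infty Y.\tag{3.5}$$
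If $a$ has frequencies at most $\Lambda$, then
$$\zeta*(a\xi)=\mathsf M_ay,\qquad\|\mathsf M_a\|_{L^p\to L^p}\le C\|a\|_\infty\quad(1\le p\le\infty).\tag{3.6}$$
To see this, note that the rescaled bilinear multiplier is $\hat\chi_1(q)\hat\zeta_1(k+q)/\hat\zeta_1(k)$. It equals $\hat\chi_1(q)$ plus a smooth symbol of order $-1$ in $k$ with compact support in $q$. It is therefore the Fourier transform of a finite measure.

### 3.3 Upper bound on the energy

We show that
$$E_0\le E_*+\rho^{-cM}.\tag{3.7}$$
Run the diffusion $dx_j=-\lambda A(x_j)\,dt+d\mathsf b_j$ from the uniform distribution, with independent Brownian motions $\mathsf b_j$. Let $t_1$ be the first time at which $\|y\|_\infty\ge R_1$, and put
$$\mathcal N(\xi)=A-A_0+\lambda\xi A.$$
Itô's formula gives, for $t\le t_1$,
$$y_t=e^{-t\Omega}y_0+\int_0^te^{-(t-s)\Omega}\operatorname{div}(\zeta*\mathcal N_s)\,ds+\Xi_t,$$
where $\Xi_t$ is the stochastic convolution with its integrand stopped at $t_1$. By (2.1) and (3.6), the middle term is at most $\Theta\lambda R_1^2\le1$.

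For fixed $(t,x)$, Cauchy–Schwarz with the kernel of $\hat\zeta^{1/2}$ and (3.5) bound the quadratic variation defining $\Xi_t(x)$ by
$$C\int_0^\infty\int_kk^2\hat\zeta(k)e^{-2s\Omega_k}\,ds\le\Theta.$$
So $|\Xi_t(x)|\le R_0$ except with probability $e^{-R_0}$. The same holds for $y_0(x)$, by Bernstein's inequality for independent variables.

Let $t_*=\rho^{M^2}$, and take a union bound over a grid in $[0,t_*]\times\mathbb T$ whose mesh is a sufficiently large power of $1/\rho$. The function $y$ is $\rho^C$-Lipschitz in $x$ and in the configuration, and the drift of each particle is at most $1$ before $t_1$. Gaussian bounds on the Brownian increments therefore control the values between grid points. With probability at least $1/2$ we obtain $\|y_t\|_\infty\le\Theta R_0<R_1$ for all $t\le t_1\wedge t_*$, and hence $t_1>t_*$.

The Feynman–Kac formula and (3.4) now give
$$e^{2\|U\|_\infty-t_*E_0}\ge L^{-3N}\int e^U\,e^{-t_*H}e^{-U}\,dx\ge\tfrac12e^{-t_*(E_*+\rho^{-cM})}.$$
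Since $\|U\|_\infty\le\rho^{CM}$, this proves (3.7).

### 3.4 Lower bound on the energy

Define
$$\beta(r)=\operatorname{sgn}(r)\min\{|r|^MR_0^{1-M},\,|r|,\,R_1\},\qquad Q=\int y\beta(y)\ge\|\beta(y)\|_2^2.$$
Call a quantity *harmless* if it is bounded by $\rho^{-c}Q+\rho^{-cM}$. Tame multiples of harmless quantities are harmless. Separating the sets where $|y|$ is below and above $R_0^{1/2}$ shows that
$$Y,\quad\|\beta(y)\|_1,\quad\|\beta'(y)\|_1,\quad|\{|y|\ge R_0\}|\quad\text{are harmless.}\tag{3.8}$$

For dyadic $R\in[R_0,R_1]$, truncate $y$ to $[-R,R]$ and subtract the mean. Call the result $y^<$, and let $y^>=y-y^<$. Then $\|y^<\|_\infty\le2R$ and $\|y^>\|_1\le2\int(|y|-R)_+$.

We use (3.1) with the field $\tilde A+Z$, where
$$\tilde A=A(y^<),\qquad Z=-c_0\,\zeta*\nabla\Omega^{-1}\beta(y),$$
and $c_0>0$ is a small constant. Put $\tilde D=(\mathsf DA)(y^<)$. Then $\mathcal H(\xi,\tilde A+Z)=\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, with
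$$\begin{aligned}
\mathrm I&=\tfrac12\langle\xi,v*\xi\rangle+\tfrac12\int\xi\operatorname{div}\tilde A+\tfrac12\int(1+\lambda\xi)(\tilde D-|\tilde A|^2),\\
\mathrm{II}&=\tfrac12\int\xi\operatorname{div}Z-\int A_0(y^<)\cdot Z,\\
\mathrm{III}&=-\tfrac12\int(1+\lambda\xi)|Z|^2,\\
\mathrm{IV}&=\tfrac12\int(1+\lambda\xi)(\mathsf D\tilde A-\tilde D+\mathsf DZ)-\int\big(\tilde A-A_0(y^<)+\lambda\xi\tilde A\big)\cdot Z.
\end{aligned}$$

*Term I.* We may replace $\xi$ by $y^<+y^>$, which gives
$$\mathrm I=\mathcal H(y^<,A)+\big\langle y^>,\,v*y^<+\tfrac12\operatorname{div}\tilde A+\tfrac\lambda2(\tilde D-|\tilde A|^2)\big\rangle+\tfrac12\langle y^>,v*y^>\rangle.$$
Since $\|k^2u\|_{\mathcal W}\le C$, the second entry in the middle bracket is at most $CR+\Theta\lambda R_1^2\le CR$. It is important that no logarithm is lost here. By (3.4),
$$\mathrm I\ge E_*-\rho^{-cM}-CR\|y^>\|_1+\tfrac12\langle y^>,v*y^>\rangle.$$

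*Term II.* We have $k^2/(2\Omega)=S$ and $k^2u/\Omega=1-S$. Using $1-S\le C\hat v$,
$$\mathrm{II}=c_0Q-c_0\langle y^>,(1-S)\beta(y)\rangle\ge(c_0-Cc_0^2)Q-\tfrac12\langle y^>,v*y^>\rangle.$$

*Term III.* We have $|Z|^2\le Cc_0^2\,\theta*|\nabla\Omega^{-1}\beta(y)|^2$. The multiplier $\nabla\Omega^{-1}$ has norm at most $C$ on $L^2$ and at most $C\log L$ on $L^1$ and $L^\infty$. By (3.5), $\mathrm{III}\ge-Cc_0^2Q-Y$.

*Term IV.* The kernels $\delta A(x)/\delta\xi(x')$, evaluated at $y^<$, and $\zeta*\nabla\Omega^{-1}$ are bounded by $\Theta$. The chain rule therefore gives
$$|\mathsf D\tilde A-\tilde D|+|\mathsf DZ|\le\Theta\,\theta*\big(1_{|y|\ge R}+|\beta'(y)|\big).$$
So the first integral is harmless, by (3.5) and (3.8). In the second, move $\zeta$ to the first factor, use (3.6), and split $y$ according to whether $|y|\le R_1$. This bounds it by $\Theta\lambda R_1^2(\|\beta(y)\|_1+Y)$, which is harmless.

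The only remaining loss is $CR\|y^>\|_1$. We remove it by averaging over $R$. There are at least $c\log\rho$ dyadic values, and
$$\sum_RR\,(|r|-R)_+\le2r\beta(r).$$
So the average loss is at most $CQ/\log\rho$. For small $c_0$ and normalized $\Psi$ we conclude that
$$\langle\Psi,H\Psi\rangle\ge E_*-\rho^{-cM}+c\langle\Psi,Q\Psi\rangle+\operatorname*{Av}_R\frac12\sum_j\big\|\big(\nabla_j+\lambda(\tilde A+Z)(x_j)\big)\Psi\big\|^2.\tag{3.9}$$

### 3.5 Proof of Proposition 2

By (3.7) and (3.9), $Q\le C(H-E_0)+\rho^{-cM}$ as quadratic forms. Since $\mathfrak n\le C+C\lambda Y\le C+C\lambda Q$, this proves (c).

It also gives $\mathbb EQ\le\rho^{-cM}$. Let $\mathcal G=\{\|y\|_\infty\le R_0\}$. Outside $\mathcal G$, the Lipschitz bound on $y$ gives $Q\ge2^{-M}\rho^{-C}$. Hence $\mu(\mathcal G^c)\le\rho^{-cM}$, which implies (b).

On $\mathcal G$ we have $\tilde A=A$. Everywhere, $\lambda|\tilde A|\le1$ and $\sum_j|\lambda Z(x_j)|^2\le CQ$. Thus (3.9) gives (a) with $1_{\mathcal G}A$ in place of $A$.

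To remove the indicator, apply this conclusion with $\ell M$ in place of $M$. On the corresponding good event, the two series differ by at most $\rho^{-cM}$. Its complement has probability at most $\rho^{-c\ell M}$, and the series of order $M$ is everywhere at most $\rho^{CM}$. This proves (a). ∎

## 4. The effective generator

Let $\mathcal L=\Psi_0^{-1}(H-E_0)\Psi_0$. It is self-adjoint on $L^2(\mu)$, with quadratic form $\frac12\|\nabla F\|^2$. Let $\mathcal L^A=\sum_j(-\frac12\Delta_j+\lambda A(x_j)\cdot\nabla_j)$. By Proposition 2(a),
$$\|(\mathcal L-\mathcal L^A)F\|\le\rho^{-cM}\|\nabla F\|_\infty.\tag{4.1}$$
We use exponentials as generating series for polynomials. A direct computation gives $\mathcal L^Ae^{\xi(f)}=\mathsf l(\xi,f)e^{\xi(f)}$, where
$$\mathsf l(\xi,f)=\xi(\Omega f)+\int\nabla f\cdot\mathcal N(\xi)-\frac12\int(1+\lambda\xi)\,\nabla f\cdot\nabla f.$$
Here $\mathcal N=\sum_{j=1}^{M+1}\lambda^j\mathcal N_j$ and $\mathcal N_j=1_{j\le M}A_j+\xi A_{j-1}$.

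Put $\mathbb E_f[\,\cdot\,]=\mathbb E[\,\cdot\,e^{\xi(f)}]/\mathbb Ee^{\xi(f)}$. Since $\mathbb E\mathcal LF=0$, (4.1) shows that at tame momenta
$$\text{the Fourier kernel of degree $n$ in $f$ of }\ \mathbb E_f\,\mathsf l(\xi,f)\ \text{ is }O(\rho^{Cn-cM}).\tag{4.2}$$

### 4.1 Cumulants

By translation invariance, the joint cumulant of $\xi(e_{k_1}),\dots,\xi(e_{k_n})$ has the form $L^31_{\sum k_i=0}\,\kappa_n(k_1,\dots,k_n)$.

**Lemma 3.** *For moderate $n\ge2$ and tame nonzero momenta,*
$$\kappa_n=\delta_{n,2}\,S+\lambda\,\delta_{n,3}\,\kappa^{(1)}+O(\Theta\lambda^2),$$
*where $\kappa^{(1)}$ is polynomially bounded, uniformly in $\rho$ and $L$.*

*Proof.* Divide (4.2) by $\sum_i\Omega_{k_i}$ and use the standard formula for cumulants of products. We get
$$\kappa_n=\delta_{n,2}\,S+\sum_{j\ge1}\lambda^j\mathcal T_{n,j}+O(\rho^{Cn-cM}).\tag{4.3}$$
Each term of $\mathcal T_{n,j}$ consists of one vertex, a multiplier (2.2), and a product of cumulants. The vertex is $\mathcal N_j$, or $\xi\,\nabla f\cdot\nabla f$ when $j=1$. The cumulants have at most $n+j$ arguments in total, and each of them is attached to the vertex.

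These multilinear maps are bounded by $\Theta$ in two norms, with a tame enlargement of the frequency cutoff:

- the supremum norm of Fourier kernels, because each term is connected and all its momentum sums run over tame balls;
- the supremum norm of cut-off cumulants in position space, by the kernel bounds for $A_j$ and (2.2).

Put $M'=\ell n$ and $M=\ell M'$. Substitute (4.3) repeatedly into the cumulants on its right side. Stop expanding a term when it contains an error factor, when its power $j$ of $\lambda$ reaches $M'$, or when no unknown cumulant remains. The unknown cumulants in a term always have at most $n+j$ arguments in total. Each substitution other than an error raises $j$ or removes two arguments. So the depth is moderate and the number of terms is tame.

By Proposition 2(b), a cut-off cumulant of moderate order $r$ is at most $\Theta R_0^r$ in position space. A term with $j\ge M'$ therefore has Fourier kernel at most $\Theta L^{3n}R_0^n(\lambda R_0)^{M'}\ll\lambda^3$. A term containing an error is at most $\rho^{CM'-cM}\ll\lambda^3$.

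A fully expanded term is $O(\Theta\lambda^j)$, by the first norm. The term of order zero is $\delta_{n,2}S$. The terms of order one are $\mathcal T_{n,1}$ evaluated on Gaussian cumulants. They vanish unless $n=3$, and are polynomially bounded. ∎

### 4.2 Fock space

Let $\mathcal F$ be the bosonic Fock space over the mean-zero functions in $L^2(\mathbb T)$, with $[a_p,a_q^*]=L^3\delta_{pq}$. We identify its vectors with polynomials in a mean-zero field $z$, where $z(e_p)=a_p^*$. Define $J$ on polynomials by
$$Je^{z(f)}=e^{\xi(f)}/\mathbb Ee^{\xi(f)}.$$
Thus $J$ is Wick ordering with respect to the true measure $\mu$; compare [16].

An operator has *type $r\to s$* if it is a normal-ordered monomial with $r$ annihilators, $s$ creators and a kernel subject to conservation of total momentum. If $r,s\ge1$, Schur's test bounds it on bounded momenta and bounded particle number, uniformly in $L$.

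For $k=p+q$ put
$$g(p,q)=\tfrac12k\cdot(pu_p+qu_q)+\tfrac12k^2u_3(p,q,-k),$$
$$g'(p,q)=\tfrac12p\cdot q+S_q\,g(k,-q)+S_p\,g(k,-p).$$
Note that $|g|\le C|k|$, and that $g=0$ unless $\min(|p|,|q|)\le k_0$. Define
$$H_0=d\Gamma(\Omega),\qquad V=\int_p\int_qg\,a_p^*a_q^*a_{p+q},\qquad V'=\int_p\int_qg'\,a_{p+q}^*a_pa_q.$$

**Proposition 4.** *For $F\in\mathcal F$ of moderate degree and with tame momenta,*
$$\|JF\|^2=\langle F,\Gamma(S)F\rangle+O(\Theta\lambda)\|F\|^2\le2\|F\|^2,\tag{4.4}$$
$$\|\mathcal LJF-J\mathcal KF\|\le\Theta\lambda^3\|F\|,\tag{4.5}$$
*where*
$$\mathcal K=H_0+\lambda(V+V')+\lambda^2\big(d\Gamma(\Sigma_1^L)+W\big).$$
*The operator $W$ is a sum of terms of types $1\to3$, $2\to2$ and $3\to1$. Their kernels are polynomially bounded, uniformly in $\rho,L$, and they send momenta at most $\Lambda$ to momenta at most $C(\Lambda+1)$. The function $\Sigma_1^L$ satisfies $|\Sigma_1^L(k)|\le C|k|$ and converges, uniformly on bounded sets, to a continuous real radial function $\Sigma_1$.*

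*Proof.* With $\mathcal C(f)=\log\mathbb Ee^{\xi(f)}$ we have
$$\langle Je^{z(f)},Je^{z(h)}\rangle=\exp\big(\mathcal C(\bar f+h)-\mathcal C(\bar f)-\mathcal C(h)\big).$$
So $J^*J$ is a sum over partitions of the incoming and outgoing variables in which every block contains variables of both kinds. Each block contributes a cumulant. Schur's test and Lemma 3 give (4.4).

On formal polynomials, $J^{-1}G(z)=\mathbb E\,G(z+\xi)$. Hence
$$J^{-1}\mathcal L^AJe^{z(f)}=e^{z(f)}\,\mathbb E_f\,\mathsf l(z+\xi,f).$$
The last factor is the normal-ordered symbol of $J^{-1}\mathcal L^AJ$, with $z$ standing for $a^*$ and $f$ for $a$. Take $M\ge\ell(1+\deg F)$. By (4.1) and (4.2), up to an error smaller than $\lambda^3\|F\|$ we may replace $\mathcal L$ by $\mathcal L^A$ and drop the part of the symbol independent of $z$. What remains is
$$z(\Omega f)-\frac\lambda2z(\nabla f\cdot\nabla f)+\int\nabla f\cdot\mathbb E_f[\mathcal N(z+\xi)-\mathcal N(\xi)].$$
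Every term is connected and contains both $z$ and $f$. We can therefore expand by Lemma 3 and bound the remainder by Schur's test.

At order $\lambda$, (3.3) gives
$$\int\nabla e_k\cdot\mathcal N_1(z)=\int_qg(k-q,q)\,z(e_{k-q})z(e_q).$$
Together with $\mathbb E_f\xi=Sf+\frac\lambda2\kappa^{(1)}(f,f)+O(\Theta\lambda^2)$, this yields $V+V'$.

At order $\lambda^2$ there is a term of type $3\to1$ containing $\kappa^{(1)}$. The other terms come from averaging $\mathcal N_2(z+\xi)$ over a Gaussian $\xi$ of mean $Sf$ and covariance $S$. Since $\mathcal N_2$ is cubic plus linear, they have the stated types or type $1\to1$.

By (3.2), the $1\to1$ coefficient is a finite sum of one-loop expressions $\int_q\varphi(k,q)$, built from polynomials, $S$, $ku_k$ and the multipliers (2.2). Terms with an identically zero intermediate momentum vanish, because $A_1$ is a gradient. Each remaining $\varphi$ is real, rotation invariant, bounded by $C|k|$, compactly supported in $q$, and continuous where $k,q,k\pm q\ne0$. Convergence of Riemann sums gives the claim about $\Sigma_1^L$. ∎

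We now identify the vertices on the energy shell. Let $d=\frac12(k\cdot p\,S_q+k\cdot q\,S_p)$ and $\varkappa=S_pS_qS_k(1-2u_3)$. From $u+\frac12=\frac1{2S}$ and $\Omega S=k^2/2$ we get the first identity below. Applying it to $g(k,-q)$ and $g(k,-p)$ gives the second:
$$2S_pS_q\,g=d-\Omega_k\varkappa,\qquad2S_k\,g'=d-(\Omega_p+\Omega_q)\varkappa.$$
If $\Omega_k=\Omega_p+\Omega_q$, the definition of $g$ also gives
$$8S_pS_q\,g=(1+S_k)(2d-k^2S_pS_q)+S_k\,p\cdot q\,(1-S_p)(1-S_q).$$
The terms quadratic in $S$ add up to $2S_pS_qS_k(\Omega_p+\Omega_q-\Omega_k)=0$. The rest is the numerator of $\mathcal M$. Thus, on the shell,
$$4gg'=4g^2\,\frac{S_pS_q}{S_k}=\mathcal M^2.\tag{4.6}$$

## 5. Dispersive estimates

In this section momenta are smoothly cut off at a tame $\Lambda\ge1$, and $L^2_t$ means $L^2([0,T\rho])$.

An *elementary symbol* is a function $\alpha(k)=a(|k|)\,m(k/|k|)$, where $m$ is a monomial of bounded degree and $a$ is supported in $[0,C\Lambda]$. Its norm is $\max_{j\le4}\sup_rr^j|a^{(j)}(r)|$. A kernel $w(p,q)$ is *admissible* if it is an integral of products $\alpha_1(p)\alpha_2(q)\alpha_3(p+q)$ of elementary symbols, with the integral of the product of norms at most $C\Lambda^C$.

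Products of admissible kernels are admissible. So are $g$ and $g'$: write the denominator of $u_3$ as in (2.2), and use that $k^2e^{-s\Omega_k}$ has norm at most $C\Lambda^2\langle s\rangle^{-2}$.

**Lemma 5.** *For elementary symbols of norm at most one and $|t|\le2T\rho$,*
$$\sup_x\Big|\int_q\alpha(q)e^{iq\cdot x-it\Omega_q}\Big|\le C\Lambda^C\langle t\rangle^{-3/2},\tag{5.1}$$
$$\sup_k\Big|\int_q\alpha_1(k-q)\alpha_2(q)e^{-it(\Omega_{k-q}+\Omega_q)}\Big|\le C\Lambda^C\langle t\rangle^{-3/2}.\tag{5.2}$$
*With Lebesgue integrals in place of sums, both bounds hold for all $t$.*

*Proof.* Assume $|t|\ge1$, and recall that $\omega'\ge c_s:=\omega'(0)>0$.

The argument for (5.1) is standard; compare [13]. The piece of $\alpha$ on a shell $|q|\sim\delta$ has bounded $\mathcal W$-norm, so we may replace it by a radial bump. Consider the Lebesgue integral with $\delta\le1$. If $|x|\le c_s|t|/2$, two radial integrations by parts give $C\delta^3\langle\delta t\rangle^{-2}$. Otherwise, angular integration produces $\sin(r|x|)/(r|x|)$, and van der Corput's lemma with $\omega''\ge c\delta$ gives $C\delta|t|^{-1}(\delta|t|)^{-1/2}$. Both bounds are at most $C\delta^{1/2}|t|^{-3/2}$, which is summable. Shells with $\delta\ge1$ cost a power of $\Lambda$.

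For the lattice sum use Poisson summation. Since $L\gg\Lambda|t|$, an image at distance $|x|\ge L/2$ contributes at most $C\delta^3(\delta|x|)^{-4}$, by nonstationary phase. Summing over these images and over $\delta\gtrsim1/L$ gives $O(L^{-3})$.

In (5.2), the sum and the integral differ by at most $C\Lambda^C|t|/L$. This is acceptable because $L\ge\rho^3$. For the integral we may assume $k\ne0$ and use the coordinates
$$r_1=|k-q|=\tfrac12(\sigma+|k|\nu),\qquad r_2=|q|=\tfrac12(\sigma-|k|\nu),\qquad\sigma\ge|k|,\quad|\nu|\le1.$$
Then $dq=\frac12r_1r_2\,d\sigma\,d\nu\,d\varphi$. Averaging over $\varphi$ turns the monomials into polynomials in the three cosines
$$\frac{|k|+\sigma\nu}{2r_1},\qquad\frac{|k|-\sigma\nu}{2r_2},\qquad\frac{k^2-r_1^2-r_2^2}{2r_1r_2}.$$
With $r=\min(r_1,r_2)$, each $\sigma$-derivative costs $C/r$, and a $\nu$-derivative costs $C\sigma/r$. The full amplitude $a$, including the factor $r_1r_2$, therefore satisfies
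$$|a|+|\partial_\nu a|\le C\sigma^2,\qquad|\partial_\sigma a|\le C\sigma,\qquad|\partial_\sigma^2a|\le C\sigma/r.$$
The last bound has integral at most $C\Lambda^C$.

The phase $\Phi=\omega(r_1)+\omega(r_2)$ satisfies $\partial_\sigma\Phi\ge c_s$. Two integrations by parts in $\sigma$ leave $O(\Lambda^Ct^{-2})$ plus a constant times
$$\frac1t\int_{-1}^1e^{-it\Phi}\frac a{\partial_\sigma\Phi}\Big|_{\sigma=|k|}\,d\nu.$$
Here $\partial_\nu^2\Phi\ge ck^2\min(|k|,1)$, and the amplitude has size and variation at most $C\Lambda^Ck^2$. Van der Corput's lemma finishes the proof. ∎

A *merging* with kernel $w$ acts on a chosen pair of variables of a not necessarily symmetric function by
$$(B^wF)(k,\dots)=\int_qw(k-q,q)\,F(k-q,q,\dots).$$
On the $(n+1)$-particle sector,
$$V^*=n\sqrt{n+1}\,\operatorname{Sym}B^g,\qquad V'=n\sqrt{n+1}\,\operatorname{Sym}B^{g'}.\tag{5.3}$$

Let $\Sigma_*\in C_c^\infty$ be radial, and put $\mathcal U(t)=\exp(-it\,d\Gamma(\Omega+\lambda^2\Sigma_*))$. In the next lemma $D=C\Lambda^C$ if $\Sigma_*=0$. Otherwise $D$ may also depend on $\Sigma_*$ and on the number of variables. The lemma follows Kato's smoothness theory [15] and the method of Iorio and O'Carroll [14].

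**Lemma 6.** *Let $t,t'\ge0$ and $t+t'\le T\rho$.*

*(i) Let $B$ be a merging whose kernel is bounded by $C\Lambda^C$ and may depend on the other variables. Then*
$$\|B\,\mathcal U(\cdot)F\|_{L^2_t}\le D\|F\|,\qquad\Big\|\int_0^t\mathcal U(t-s)B^*F(s)\,ds\Big\|\le D\|F\|_{L^2_t}.$$

*Now let $B,\tilde B$ be mergings with admissible kernels.*

*(ii) If their pairs coincide or overlap, then $\|B\,\mathcal U(t)\tilde B^*\|\le D\langle t\rangle^{-3/2}$.*

*(iii) If their pairs are disjoint, then*
$$\Big\|\int_0^tB\,\mathcal U(t'+t-s)\tilde B^*F(s)\,ds\Big\|^2\le D\int_0^t\|B\,\mathcal U(t'+t-s)F(s)\|^2\,ds.$$

*Proof.* In (ii), the factors $e^{-it\lambda^2\Sigma_*}$ can be absorbed into the elementary symbols. For equal pairs the operator is a multiplier, bounded by (5.2). For overlapping pairs, decompose both kernels into products. Up to bounded multipliers on the left and right, the operator is then
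$$F\mapsto\int_q\alpha(q)e^{-it\Omega_q}F(p_1+q,p_2-q).$$
In position space this is multiplication by the function in (5.1).

For (i), first let $\Sigma_*=0$. Multiplication by the kernel commutes with $\mathcal U$, so we may assume that the kernel is a product of radial cutoffs. Then (ii), Young's inequality and a $TT^*$ argument prove both bounds. Duhamel's formula gives the case $\Sigma_*\ne0$.

In (iii), $B$ and $\tilde B^*$ act on different tensor factors. Apply the second bound of (i) in the factor on which $\tilde B^*$ acts. ∎

**Lemma 7.** *Let $F(t)$ be bounded, with a fixed number of variables and bounded momenta, and suppose that $\|(i\partial_t-H_0)F\|=O(\lambda)$. If $\mathcal O$ has type $2\to2$ or $3\to1$ and a bounded, compactly supported kernel, then $\|\mathcal OF\|_{L^2_t}=O(\lambda^{-1/2})$.*

*Proof.* The first bound of Lemma 6(i) holds for $\mathcal O$. For type $2\to2$, fix one outgoing momentum and integrate over it afterwards. For type $3\to1$, use Cauchy–Schwarz in one incoming momentum. By Duhamel's formula, $\|\mathcal OF\|_{L^2(I)}=O(1)$ on every interval $I$ of length $1/\lambda$. It takes $O(1/\lambda)$ such intervals to cover $[0,T\rho]$. ∎

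## 6. A bound on recombination under the true dynamics

Let $G\in L^2(\mu)$ be any unit vector, and put $\psi(t)=J^*e^{-it\mathcal L}G$, with components $\psi_n$. Let $\Pi_\Lambda$ project onto states with all momenta at most $\Lambda$. By (4.4), $\|\Pi_\Lambda\psi_n(t)\|\le2$ for moderate $n$ and tame $\Lambda$. Define
$$X(n,\Lambda)=\|\Pi_\Lambda V^*\psi_{n+1}\|_{L^2_t}.$$

**Proposition 8.** *For fixed $n\ge1$ and $\Lambda\ge k_0+1$, and all large $\rho$,*
$$X(n,\Lambda)\le C(n\Lambda)^C,$$
*with $C$ independent of $n$, $\Lambda$ and $G$.*

*Proof.* First let $n$ be moderate and $\Lambda$ tame, and let $D$ denote quantities of the form $C(n\Lambda)^C$. By (4.5),
$$(i\partial_t-H_0)\Pi_{2\Lambda}\psi_{n+1}=\lambda\Pi_{2\Lambda}V^*\psi_{n+2}+\lambda\Pi_{2\Lambda}V'^*\Pi_{4\Lambda}\psi_n+O(D\lambda^2).\tag{6.1}$$
The support of $g$ gives $\Pi_\Lambda V^*=\Pi_\Lambda V^*\Pi_{2\Lambda}$. We may therefore insert smooth cutoffs in the kernels below. We have
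$$\Big\|\int_0^t\Pi_\Lambda V^*e^{-i(t-s)H_0}V'^*F(s)\,ds\Big\|_{L^2_t}\le D\|F\|_{L^2_t}.\tag{6.2}$$
Indeed, by (5.3) the operator is a sum over polynomially many pairs of pairs. For equal or overlapping pairs use Lemma 6(ii) and Young's inequality. For disjoint pairs use (iii) and then (i).

Divide $[0,T\rho]$ into $\mathsf k$ equal intervals, in the spirit of the partial time integration of Erdős and Yau [11]. Write $X'=X(n+1,2\Lambda)$, and let $X_I,X'_I$ be the corresponding norms over one interval $I$. Apply Duhamel's formula to (6.1), starting at the left end of $I$. Lemma 6(i) and (6.2) give
$$X_I\le D\big(1+\lambda|I|^{1/2}X_I'+\lambda|I|^{1/2}+\lambda^2|I|\big)\le D\big(1+\mathsf k^{-1/2}X_I'\big).$$
Summing the squares gives $X^2\le D(\mathsf k+X'^2/\mathsf k)$. Choosing $\mathsf k=\lfloor X'\rfloor+1$, we obtain
$$X(n,\Lambda)^2\le C(n\Lambda)^C\big(1+X(n+1,2\Lambda)\big).\tag{6.3}$$

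Now fix $n$ and $\Lambda$, and put $x_j=\log(1+X(n+j,2^j\Lambda))$ for $0\le j\le\ell$. By (6.3),
$$x_j\le\tfrac12x_{j+1}+C\big(1+j+\log(n\Lambda)\big).$$
Trivially $x_\ell\le C\log\rho$. Since $2^\ell\ge\log\rho$, iteration gives $x_0\le C+C\log(n\Lambda)$. ∎

## 7. The cascade

For a real admissible kernel $w$ define
$$\Sigma^w(k)=-2i\int_0^\infty ds\int\frac{dq}{(2\pi)^3}\,(wg)(k-q,q)\,e^{-is(\Omega_{k-q}+\Omega_q-\Omega_k)}.$$
By Lemma 5 and dominated convergence, $\Sigma^w$ is continuous; at $k=0$ we use $|g|\le C|k|$. Moreover
$$\operatorname{Im}\Sigma^w(k)=-2\pi\int wg\;\mathsf s_k(dq).\tag{7.1}$$
This is Fourier inversion for the density of $\Omega_{k-q}+\Omega_q$. The expression for that density in the variables $r_1,r_2$ is continuous at the value $\Omega_k$, because strict convexity gives $|r_1-r_2|<|k|<r_1+r_2$ on the curve (1.2).

Put $\Sigma=\Sigma_1+\Sigma^{g'}$ and $\Delta=\operatorname{Re}\Sigma$. These functions are radial. By (4.6) and (7.1), $\operatorname{Im}\Sigma=-\gamma/2$.

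Fix $m>n_0$ and $\varepsilon>0$. Let $\Lambda_m=\max_a|P_a|+1+mk_0$. Choose a radial $\Sigma_*\in C_c^\infty$ with $|\Sigma_*-\Sigma|\le\varepsilon$ for $|k|\le\Lambda_m$, and use it to define $\mathcal U$. Constants written $C_*$ may depend on $m$ and $\varepsilon$.

Let $\phi(0)$ be the positive multiple of $\prod_az(e_{P_a^L})$ with $\langle\phi(0),\Gamma(S)\phi(0)\rangle=1$. No subfamily of these momenta sums to zero, so all their joint cumulants vanish. Hence $J\phi(0)$ is an ordinary product, and by (4.4),
$$\Psi(0)=(1+o(1))\,\Psi_0\,J\phi(0).$$
Define $\phi=\sum_{n=n_0}^m\phi_n$ by
$$\phi_{n_0}(t)=\mathcal U(t)\phi(0),\qquad\phi_{n+1}(t)=-i\lambda\int_0^t\mathcal U(t-s)V\phi_n(s)\,ds.\tag{7.2}$$
All momenta in $\phi$ are at most $\Lambda_m$. Lemma 6(i) gives $\|\phi_n(t)\|\le C_*$, so Lemma 7 applies to $\phi_n$.

The next lemma says that a merging can only undo the most recent splitting. The surviving term is treated as in Davies' weak coupling limit [6].

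**Lemma 9.** *Let $w$ be real, symmetric and admissible, and let $B^w$ merge the first two variables into $k_1$. For $n_0\le n<m$,*
$$\big\|\sqrt{n+1}\,B^w\phi_{n+1}-\lambda\Sigma^w(k_1)\phi_n\big\|_{L^2_t}\to0\qquad(\rho\to\infty).$$

*Proof.* We first show by induction that, for a merging $B$ with kernel $w$ acting on any pair,
$$\sup_{t\le T\rho}\int_0^{T\rho-t}\|B\,\mathcal U(t')\phi_n(t)\|^2\,dt'\le C_*\lambda^2\log\rho.\tag{7.3}$$
For $n=n_0$ the integrand is $O(L^{-3})$, because $\phi_{n_0}$ consists of plane waves.

For the inductive step, use (5.3) to write (7.2) as a sum over the pair produced by $V$. If this pair equals or overlaps the pair of $B$, Lemma 6(ii) bounds its contribution to $B\,\mathcal U(t')\phi_{n+1}(t)$ by $C_*\lambda\langle t'\rangle^{-1/2}$. If the pairs are disjoint, Lemma 6(iii) bounds the square of its contribution by
$$C_*\lambda^2\int_0^t\|B\,\mathcal U(t'+t-s)\phi_n(s)\|^2\,ds.\tag{7.4}$$
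Integrating in $t'$ and using $\lambda^2t\le T$ proves (7.3).

Now decompose $\sqrt{n+1}\,B^w\phi_{n+1}(t)$ in the same way.

*Disjoint pairs.* Integrate (7.4), with $t'=0$, over $t$. By (7.3) the squared $L^2_t$ norm is at most $C_*\lambda^2\log\rho$.

*Overlapping pairs.* The contribution has the form $\lambda\int_0^t\mathcal O(s)\phi_n(t-s)\,ds$. Here $\mathcal O(s)$ has type $2\to2$, a uniformly bounded kernel, and norm at most $C_*\langle s\rangle^{-3/2}$. By Lemma 7 its $L^2_t$ norm is at most
$$C_*\int_0^\infty\min\{\lambda^{1/2},\langle s\rangle^{-3/2}\}\,ds\to0.$$

*Equal pairs.* The symmetrization averages over $n(n+1)/2$ pairs. With $\tilde\Omega=\Omega+\lambda^2\Sigma_*$, the contribution is therefore
$$-2i\lambda\int_0^t\Big(\int_qwg\,e^{-is(\tilde\Omega_{k_1-q}+\tilde\Omega_q-\tilde\Omega_{k_1})}\Big)\,\mathcal U(s)\phi_n(t-s)\,ds.$$
The bracket is at most $C_*\langle s\rangle^{-3/2}$. For fixed $s$ it converges, uniformly in $k_1$, to the inner integral in $\Sigma^w$. Also $\|\mathcal U(s)\phi_n(t-s)-\phi_n(t)\|\le C_*\min(1,\lambda s)$. So the contribution differs from $\lambda\Sigma^w(k_1)\phi_n(t)$ by at most $\lambda(o(1)+C_*\langle t\rangle^{-1/2})$, which tends to zero in $L^2_t$. ∎

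Consider the branching process that starts from $P_1,\dots,P_{n_0}$, and in which a particle $k$ splits into $(k-q,q)$ at rate $\pi\mathcal M^2\,\mathsf s_k(dq)$. It conserves the energy $\mathcal E=\sum_a\Omega_{P_a}$.

By (1.2), $\mathsf s_k$ has mass at most $Ck^2\le C\Omega_k$. By (4.6), $\mathcal M$ is bounded on the shell for bounded $k$. So the total jump rate is bounded, and the number of jumps is dominated by a Poisson variable. The intensity measure of the process solves (1.1).

Let $\pi_n(\tau)$ be the symmetrized law of the process at time $\tau$, restricted to $n$-particle configurations. Write $\operatorname{LIM}$ for $\limsup_{\varepsilon\to0}\limsup_{\rho\to\infty}$.

**Lemma 10.** *Let $\nu_n^\rho(\tau)$ be the measure $h\mapsto\langle\phi_n(\tau\rho),h\,\phi_n(\tau\rho)\rangle$. As $\rho\to\infty$ and then $\varepsilon\to0$, the measure $\prod_jS_{k_j}\,\nu_n^\rho(\tau)$ converges weakly to $\pi_n(\tau)$, uniformly in $\tau\le T$. Moreover, with $C$ independent of $n$ and $m$,*
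$$\operatorname{LIM}\sup_{t\le T\rho}\|\phi_n(t)\|^2\le\frac{C^{n}}{(n-n_0)!}.\tag{7.5}$$

*Proof.* The measure $\nu_{n_0}^\rho$ is explicit. For a real polynomial $h$, (7.2) gives
$$\frac d{dt}\langle\phi_{n+1},\Gamma(h)\phi_{n+1}\rangle=2\lambda^2\langle\phi_{n+1},\Gamma(h)\,d\Gamma(\operatorname{Im}\Sigma_*)\phi_{n+1}\rangle+2\lambda\operatorname{Im}\langle V^*\Gamma(h)\phi_{n+1},\phi_n\rangle.$$
Apply Lemma 9 with $w=g\cdot(h\otimes h)$, and use (5.3) and (7.1). For $\mathsf h=h^{\otimes(n+1)}$, the measures $\nu^\rho$ then satisfy the time-integrated form of
$$\begin{aligned}\frac d{d\tau}\int\mathsf h\,d\nu_{n+1}={}&2\int\mathsf h\sum_j\operatorname{Im}\Sigma_*(k_j)\,d\nu_{n+1}\\&+4\pi n\iint g(k_1-q,q)^2\,\mathsf h(k_1-q,q,k_2,\dots,k_n)\,\mathsf s_{k_1}(dq)\,d\nu_n,\end{aligned}\tag{7.6}$$
up to an error that tends to zero uniformly in $\tau$.

These test functions span a dense set of symmetric continuous functions on the relevant compact set. The measures are bounded and asymptotically equicontinuous in $\tau$, and every limit point solves (7.6). This triangular system has a unique solution, which depends continuously on $\Sigma_*$. So, as $\rho\to\infty$ and then $\varepsilon\to0$, the measures converge to the solution $\nu_n$ of (7.6) with $2\operatorname{Im}\Sigma_*$ replaced by $-\gamma$.

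By (4.6), multiplication by $\prod_jS_{k_j}$ turns this system into the forward equation of the branching process. This proves the first claim.

Finally, $\nu_n$ is supported where $\sum_j\Omega_{k_j}=\mathcal E$. There the total gain rate $4\pi\sum_j\int g^2\,d\mathsf s_{k_j}$ is bounded independently of $n$, and the loss term is nonpositive. Integrating (7.6) with $\mathsf h=1$ gives (7.5). ∎

**Proposition 11 (norm approximation).**
$$\lim_{m\to\infty}\operatorname{LIM}\sup_{t\le T\rho}\big\|e^{-it\mathcal L}J\phi(0)-J\phi(t)\big\|=0.$$

*Proof.* Let $G$ and $\psi$ be as in Section 6. By (4.5),
$$\big|\langle G,e^{it\mathcal L}J\phi(t)-J\phi(0)\rangle\big|\le\int_0^{T\rho}\big|\langle\psi,(\mathcal K-i\partial_s)\phi\rangle\big|\,ds+o(1).$$
By (7.2),
$$\begin{aligned}(\mathcal K-i\partial_s)\phi={}&\lambda\sum_{n<m}\big(V'\phi_{n+1}-\lambda\,d\Gamma(\Sigma^{g'})\phi_n\big)+\lambda V'\phi_{n_0}+\lambda^2W\phi\\&+\lambda^2d\Gamma(\Sigma_1^L+\Sigma^{g'}-\Sigma_*)\phi+\lambda V\phi_m-\lambda^2d\Gamma(\Sigma^{g'})\phi_m.\end{aligned}$$
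We estimate the contributions to the time integral, uniformly in $G$.

- The sum contributes $o(1)$, by Lemma 9, (5.3) and Cauchy–Schwarz in time.
- The term $\lambda V'\phi_{n_0}$ contributes $O(\rho^{1/2}L^{-3/2})$.
- The term $\lambda^2W\phi$ contributes $O(\lambda^{1/2})$, by Lemma 7. For types $2\to2$ and $3\to1$, apply the lemma to $\phi$. For type $1\to3$, apply it to the adjoint acting on the cut-off $\psi$, which is allowed by (6.1).
- The next term contributes at most $Cm(\varepsilon+o(1))\sup_t\|\phi(t)\|$. This vanishes under $\operatorname{LIM}$, by (7.5).

For the last two terms, Proposition 8 gives
$$\lambda\int_0^{T\rho}|\langle\psi,V\phi_m\rangle|\,ds\le\sqrt T\,X(m,\Lambda_m)\sup_t\|\phi_m\|\le Cm^C\sup_t\|\phi_m\|,$$
and Lemma 5 gives $\|d\Gamma(\Sigma^{g'})\phi_m\|\le Cm^C\|\phi_m\|$.

By (7.5), the $\operatorname{LIM}$ in the statement is at most $Cm^C\big(C^m/(m-n_0)!\big)^{1/2}$. This tends to zero as $m\to\infty$. ∎

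## 8. Proof of Theorem 1

**Part (a).** By (4.4) and polarization,
$$\langle J\phi(0),J\phi(t)\rangle=\exp\Big(-it\sum_a(\Omega+\lambda^2\Sigma_*)(P_a^L)\Big)+o(1).$$
Now use Proposition 11 and $\Sigma=\Delta-i\gamma/2$.

**Part (b).** We may assume $h\ge0$. Define the seminorm $|F|_h^2=\sum_kh(k)\|b_k(F\Psi_0)\|^2$. The $b_k$ are unbounded, so we first show that
$$|F|_h^2\le C\|F\|\,\|\mathcal LF\|+C\lambda\big(\|F\|^2+\|\mathcal LF\|^2\big).\tag{8.1}$$

Bound $h/\Omega$ by a function in $C_c^\infty$. Its convolution kernel is at most $C\theta_1$ in modulus. Schur's test in the particle indices then gives $|F|_h^2\le C\mathcal Z$, where $\mathcal Z=\mathbb E[\mathfrak n|\nabla F|^2]$.

Since $|\nabla\theta_1|\le C\theta_1$, we have $|\nabla\mathfrak n|^2\le C\lambda^2\mathfrak n$. Integration by parts gives
$$\mathcal Z\le2\|\mathfrak nF\|\,\|\mathcal LF\|+C\lambda\|F\|\,\mathcal Z^{1/2}.$$
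Proposition 2(c), applied to $\mathfrak n^{1/2}F$, gives
$$\|\mathfrak nF\|^2\le C\|\mathfrak nF\|\,\|F\|+C\lambda(\mathcal Z+\|F\|^2).$$
Hence $\|\mathfrak nF\|\le C\|F\|+C(\lambda\mathcal Z)^{1/2}$. Substituting this into the bound for $\mathcal Z$ proves (8.1).

Apply (8.1) to $F=e^{-it\mathcal L}J\phi(0)-J\phi(t)$. Proposition 4 and Lemma 10 give $\operatorname{LIM}\sup_t\|\mathcal LF\|\le2\mathcal E$. So Proposition 11 also holds in the seminorm $|\cdot|_h$.

It remains to evaluate $|J\phi|_h$. For $F=J\phi$, the definition of $J$ gives $\widehat{F'}(k)=Ja_k\phi$. Therefore
$$\Psi_0^{-1}b_k(F\Psi_0)=\sqrt{\frac{S_k}{L^3}}\,Ja_k\phi-\frac{i\lambda}{\sqrt{2\Omega_kL^3}}\,\frac k{|k|}\cdot\widehat{\xi\nabla F'}(k).$$
For $k\in\operatorname{supp}h$, only bounded frequencies of $\xi$ enter the last term. By Plancherel, Proposition 2(b) and (4.4), its squared seminorm is at most $C_*\lambda^2R_0^2+o(1)=o(1)$. Using (4.4) for the first term, we get
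$$|J\phi(\tau\rho)|_h^2=\sum_{n\le m}\int\sum_{j=1}^nh(k_j)\prod_{i=1}^nS_{k_i}\,d\nu_n^\rho(\tau)+o(1).$$
Let $\rho\to\infty$, then $\varepsilon\to0$, then $m\to\infty$. By Lemma 10 and the Poisson bound on the number of jumps, the right side converges uniformly in $\tau$ to
$$\sum_n\int\sum_jh(k_j)\,d\pi_n(\tau)=\int h\,df_\tau.\qquad\blacksquare$$
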